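\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\fpmod}{mod}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\oT}{\overline{\mathcal{T}}}
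\newcommand{\oF}{\overline{\mathcal{F}}}

\begin{document}
\title{Lifting torsion pairs and moving stable modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare general projective presentations and moduli spaces of stable modules over a finite dimensional algebra $A$ by lifting numerical torsion pairs to modules over a large field. We show that $A$ is $E$-finite if and only if all moduli spaces of stable modules are finite, and that $A$ is $E$-tame if and only if they all have dimension at most one. In every other case their dimension grows quadratically and $A$ is strictly wild. We also prove that positive multiples of wild weights are wild. As a consequence, Demonet's conjecture is equivalent, algebra by algebra, to the stable second brick Brauer--Thrall conjecture. We prove both conjectures for algebras with two simple modules.
\end{abstract}
\maketitle

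\section{Introduction}
A classical way to measure the complexity of a finite dimensional algebra $A$ is to count the parameters on which its indecomposable modules depend. By the second Brauer--Thrall theorem and by Drozd's theorem \cite{Dr}, an algebra over an algebraically closed field has finitely many indecomposables, or has one-parameter families and no larger ones, or is wild. From the point of view of torsion pairs and t-structures, however, most indecomposable modules play no role. What matters there are bricks and, among them, the stable modules of King \cite{Ki}, which have good moduli spaces.

Silting theory offers a second measure of complexity. Following Derksen and Fei \cite{DF}, one attaches to each class in $K_0(\proj(A))$ a general two-term complex of projective modules and studies its self-extensions. This leads to the $E$-finite and $E$-tame algebras of Asai and Iyama \cite{AI}. An algebra is $E$-finite if every class comes from a two-term presilting complex, and it is $E$-tame if two general complexes of the same class never have extensions with each other.

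How the two measures are related is a basic question behind several conjectures. The second brick Brauer--Thrall conjecture \cite{Mo,STV} predicts that an algebra with infinitely many bricks has infinitely many of the same dimension. Its stable version, due to Pfeifer \cite{Pf}, asks for these bricks to be stable. Demonet \cite{De} asked whether an algebra with infinitely many bricks can be $E$-finite; the expected answer is no.

It is known that an $E$-finite algebra has no families of stable modules (see \cite{BST,Pf,Yu}). The converse was proved for $E$-tame algebras in \cite{Pf}, building on \cite{AI,GLFS}. It is also known that tame algebras are $E$-tame \cite{PY} and that their stable modules are parametrized by points and rational curves (see \cite{CK}). To the best of our knowledge, it has remained open whether an algebra that is not $E$-tame must have any family of stable modules at all.

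In this paper, we settle these comparison problems for all algebras. Write $m(A)$ for the supremum of the dimensions of the moduli spaces of stable $A$-modules.

\begin{theorem*}[see Corollary \ref{trichotomy}]
Let $A$ be a finite dimensional algebra over an algebraically closed field. Then $m(A)$ is $0$, $1$ or $\infty$, and the following holds.
\begin{enumerate}
\item $m(A)=0$ if and only if $A$ is $E$-finite.
\item $m(A)\leq 1$ if and only if $A$ is $E$-tame. In this case, every irreducible component of a moduli space of stable modules is a point or a rational curve.
\item If $A$ is not $E$-tame, then, for a suitable weight, the dimension of the moduli spaces grows quadratically with the dimension of the modules, and $A$ is strictly wild.
\end{enumerate}
\end{theorem*}

Our use of lifting resembles that of Marks and Zvonareva \cite{MZ}. They lift a t-structure by closing it under directed homotopy colimits, and they recognize lifted classes by testing large objects against small ones. In the case of HRS-t-structures, this amounts to the lifting of torsion pairs from \cite{CB}, which we use. Our large objects are the finite dimensional modules over $A\otimes_k\Omega$, for a big field $\Omega$. In Section \ref{lifting}, we show that such a module, if stable, lies in the lifted torsion class precisely when it does not move in a family.

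In Section \ref{moving}, we produce stable modules outside the lifted torsion class from the generic projective presentation. The tool is a bound on the tangent space of a determinantal locus, of the kind familiar from Brill--Noether theory and from \cite{DF,Sc}. In Section \ref{scaling}, we combine it with generic division algebras, which were used in a similar way for the non-commutative rank in \cite{DM,IQS}. This gives the statement on the wild case, and it shows that wildness of a class in $K_0(\proj(A))$ depends only on the ray it spans (see Theorem \ref{rays}).

Finally, Sections \ref{two} and \ref{bricks} contain applications to the conjectures above. Demonet's conjecture turns out to be equivalent to the stable second brick Brauer--Thrall conjecture, and both hold for algebras with two simple modules. We stress that we do not prove them in general. What remains open is exactly the existence of an $E$-finite algebra with infinitely many bricks.

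\section{Preliminaries}
\subsection{Notation.}
Throughout, $k$ is an algebraically closed field and $A$ is a non-zero finite dimensional $k$-algebra, which we may assume to be basic. We write $\Mod(A)$, $\fpmod(A)$ and $\proj(A)$ for the categories of all, of finite dimensional and of finite dimensional projective right $A$-modules. The standard duality is denoted by $\mathfrak{D}$ and the Nakayama functor by $\nu$. The symbols $\hom$ and $\ext^1$ stand for the dimensions of $\Hom$ and $\Ext^1$. For a dimension vector $d$, we write $|d|$ for the total dimension.

We fix an algebraically closed extension $\Omega$ of $k$ of infinite transcendence degree. By a {\bf field} we mean a field $L$ with $k\subseteq L\subseteq\Omega$, and we set $A_L=A\otimes_kL$. The indecomposable projective modules of $A$ and of $A_L$ correspond to each other. So all notions below make sense for $A_L$, with dimensions taken over $L$. Modules are finite dimensional unless stated otherwise. An $A_\Omega$-module is {\bf defined over $L$} if it is isomorphic to $M\otimes_L\Omega$ for some $A_L$-module $M$.

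\subsection{Numerical torsion pairs.}
A {\bf weight} is an element $\theta$ of $K_0(\proj(A))$. We write it as $\theta=[P_0]-[P_1]$, where $P_0$ and $P_1$ have no common non-zero summand, and we put $\theta(M)=\hom(P_0,M)-\hom(P_1,M)$. In particular, $[A](M)=\dim M$. Consider the classes
\begin{align*}
\T_\theta&=\{M\mid \theta(Q)>0 \text{ for all quotients } Q\neq0 \text{ of } M\},\\
\F_\theta&=\{M\mid \theta(N)<0 \text{ for all submodules } N\neq0 \text{ of } M\},
\end{align*}
and the classes $\oT_\theta$ and $\oF_\theta$ defined by the corresponding weak inequalities. Then $(\T_\theta,\oF_\theta)$ and $(\oT_\theta,\F_\theta)$ are torsion pairs (see \cite{BKT}). The {\bf semistable} modules form the abelian length category $\W_\theta=\oT_\theta\cap\oF_\theta$, whose simple objects are the {\bf $\theta$-stable} modules. A module is {\bf stable} if it is $\theta$-stable for some $\theta$. Stable modules over an algebraically closed field are {\bf bricks}, that is, their endomorphisms are scalars.

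The {\bf slope} of $M\neq0$ with respect to $\theta$ is $\theta(M)/\dim M$. Let $s$ be the maximal slope of a submodule of $M$, and let $\eta$ be a weight which is a positive multiple of $\theta-s[A]$. Then $M$ lies in $\oF_\eta$. Its $\oT_\eta$-torsion part is the largest submodule of slope $s$, and it lies in $\W_\eta$. In particular, $M$ has an $\eta$-stable submodule of slope $s$.

\subsection{Presentations.}
The elements of $\Hom(\theta):=\Hom_A(P_1,P_0)$ are the {\bf presentations of weight $\theta$}. For such an $f$, let $C_f$ be the cokernel of $f$ and $K_f$ the kernel of $\nu f$. Since $\Hom(M,\nu P)\cong\mathfrak{D}\Hom(P,M)$ for projective $P$, every module $M$ gives an exact sequence
\begin{equation}\label{sequence}
0\longrightarrow\Hom(C_f,M)\longrightarrow\Hom(P_0,M)\longrightarrow\Hom(P_1,M)\longrightarrow\mathfrak{D}\Hom(M,K_f)\longrightarrow0
\end{equation}
with middle map $\Hom(f,M)$. Hence
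\begin{equation}\label{euler}
\theta(M)=\hom(C_f,M)-\hom(M,K_f).
\end{equation}
Passing to $A^{op}$ and to the presentation $\Hom_A(f,A)$ exchanges $C_f$ and $K_f$, up to $\mathfrak{D}$, and changes the sign of $\theta$. This is what we mean by dual statements.

View presentations as complexes in degrees $-1$ and $0$. For two-term complexes $f$ and $g$ in $K^b(\proj(A))$, we set
$$e(f,g):=\dim\Hom_{K^b(\proj(A))}(f,g[1])=\hom(C_g,K_f).$$
This function is upper semicontinuous, and $e(\theta,\eta)$ denotes its minimum on $\Hom(\theta)\times\Hom(\eta)$. A general map $P_1\oplus Q\longrightarrow P_0\oplus Q$ is homotopy equivalent to an element of $\Hom(\theta)$. Therefore $e(\theta,\eta)\leq e(f,g)$ for all two-term complexes $f$ and $g$ of classes $\theta$ and $\eta$.

A weight $\theta$ is {\bf rigid} if $e(f,f)=0$ for some $f$ in $\Hom(\theta)$. It is {\bf tame} if $e(\theta,\theta)=0$, and {\bf wild} otherwise. Positive multiples of rigid (respectively, tame) weights are rigid (respectively, tame). The algebra $A$ is {\bf $E$-finite} (respectively, {\bf $E$-tame}) if all weights are rigid (respectively, tame).

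We also consider presentations over $\Omega$, that is, elements of $\Hom(\theta)\otimes_k\Omega$. Such an $f$ is {\bf generic} if its coordinates with respect to a basis of $\Hom(\theta)$ are algebraically independent over $k$. Generic pairs $(f,g)$ are defined in the same way. We write $L_f$ for the algebraic closure of the field generated by the coordinates of $f$, so that $C_f$ and $K_f$ are defined over $L_f$. For a generic pair of weight $\theta$, we have $L_f\cap L_g=k$ and $e(f,g)=e(\theta,\theta)$. Moreover, $\theta$ is rigid if and only if $e(f,f)=0$ for generic $f$.

\begin{lemma}\label{closed}
Let $f$ and $g$ be presentations of weight $\theta$ over $\Omega$, with $f$ generic. If $K_f$ has a submodule of dimension vector $d$, then so does $K_g$. The dual statement holds for quotients of $C_f$.
\end{lemma}

\begin{proof}
Let $G$ be the projective $k$-scheme of submodules of $\nu P_1$ of dimension vector $d$. The pairs $(g,N)$ with $\nu g(N)=0$ form a closed subscheme of $\Hom(\theta)\times G$. Its image in $\Hom(\theta)$ is closed and contains the generic point.
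\end{proof}

\subsection{Moduli spaces.}\label{moduli}
Let $d$ be a dimension vector with $\theta(d)=0$. King \cite{Ki} constructed a projective moduli space $\M^{ss}_\theta(d)$ of semistable modules, as the $\operatorname{Proj}$ of a graded ring of semi-invariants. It has an open subset $\M^s_\theta(d)$ whose points over an algebraically closed field $L$ are the isomorphism classes of $\theta$-stable $A_L$-modules of dimension vector $d$. We set
$$m(A):=\sup_{\theta,d}\dim\M^s_\theta(d).$$
A $\theta$-stable $A_\Omega$-module $S$ is an $\Omega$-point of some $\M^s_\theta(d)$. Let $k(S)$ be the algebraic closure of its residue field. This is the smallest algebraically closed field over which $S$ is defined, and
\begin{equation}\label{trdeg}
\trdeg_kk(S)\leq\dim\M^s_\theta(d).
\end{equation}
If $\M^s_\theta(d)$ is not empty, equality holds for some $S$.

For $l\geq1$ and $f$ in $\Hom(l\theta)$, the function $M\mapsto\det\Hom(f,M)$ is a homogeneous element of positive degree in King's ring. So a power of it is a section of an ample line bundle on $\M^{ss}_\theta(d)$. By \eqref{sequence} and \eqref{euler}, it vanishes at $M$ if and only if $\Hom(C_f,M)\neq0$, if and only if $\Hom(M,K_f)\neq0$. We will use the following theorem of \cite{DW,SV} (see \cite{AI,Fe} for this formulation): for every $\theta$-semistable module $M$, there are $l\geq1$ and $f$ in $\Hom(l\theta)$ such that $\Hom(f,M)$ is invertible.

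\section{Lifting torsion pairs via field extensions}\label{lifting}

We first record how the numerical classes behave when the field grows.

\begin{lemma}\label{extension}
Let $L\subseteq L'$ be fields and let $M$ be an $A_L$-module. If $M$ lies in one of the classes $\T_\theta$, $\oT_\theta$, $\F_\theta$ or $\oF_\theta$, then so does $M\otimes_LL'$. In particular, torsion parts commute with $-\otimes_LL'$. If $L$ is algebraically closed and $M$ is $\theta$-stable, then $M\otimes_LL'$ is $\theta$-stable.
\end{lemma}

\begin{proof}
Suppose that $M\otimes_LL'$ has a submodule of dimension vector $d$. Then the projective $L$-scheme of submodules of $M$ of dimension vector $d$ is not empty, so it has a point over an extension of $L$ of finite degree $r$. Restricting scalars, we obtain a submodule of $M^r$ of dimension vector $rd$. As $\F_\theta$ and $\oF_\theta$ are closed under finite direct sums, the claim follows for these classes. The other two are dual. If $L$ is algebraically closed, we can take $r=1$, which gives the last assertion.
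\end{proof}

Let $L$ be an algebraically closed field. By \cite[Section 4.4]{CB}, the torsion pair $(\oT_\theta,\F_\theta)$ in $\fpmod(A_L)$ gives rise to a torsion pair
$$(\mathbf{T}^L_\theta,\mathbf{F}^L_\theta):=(\varinjlim\oT_\theta,\varinjlim\F_\theta)$$
in $\Mod(A_L)$. We call it the {\bf lifted torsion pair}. It corresponds to the lift of the associated HRS-t-structure (see \cite[Section 5]{MZ}). Every $A_\Omega$-module can be viewed as a large $A_L$-module, and we ask where the stable ones end up.

\begin{proposition}\label{criterion}
Let $L$ be an algebraically closed field and let $S$ be a $\theta$-stable $A_\Omega$-module. Then the following are equivalent.
\begin{enumerate}
\item $S$ is defined over $L$;
\item $S$ lies in $\mathbf{T}^L_\theta$;
\item $S$ does not lie in $\mathbf{F}^L_\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
$(1)\Rightarrow(2)$: As an $A_L$-module, $S$ is a direct sum of copies of a $\theta$-stable module.

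$(2)\Rightarrow(3)$: This holds since $S\neq0$.

$(3)\Rightarrow(1)$: The torsion part of $S$ is a non-zero direct limit of modules in $\oT_\theta$. Hence there is a non-zero map to $S$ from a finite dimensional $A_L$-module $M$ in $\oT_\theta$. It extends to a non-zero map $M\otimes_L\Omega\longrightarrow S$ of $A_\Omega$-modules. By Lemma \ref{extension}, this map vanishes on the $\T_\theta$-torsion part of $M$, so we may assume that $M$ is semistable. Then $S$ is a composition factor of $M\otimes_L\Omega$ in $\W_\theta$. Again by Lemma \ref{extension}, all these factors are defined over $L$.
\end{proof}

Together with \eqref{trdeg}, the case $L=k$ gives the following test for families.

\begin{corollary}\label{test}
The spaces $\M^s_\theta(d)$ are finite for all $d$ if and only if no $\theta$-stable $A_\Omega$-module lies in $\mathbf{F}^k_\theta$.
\end{corollary}

So we need a source of stable modules in the lifted torsion-free class. We will find them inside the kernels, and on top of the cokernels, of generic presentations.

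\section{Moving stable modules}\label{moving}

For a presentation $f$ over $\Omega$ and an $A_\Omega$-module $M$, let $V_f(M)$ be the subspace of $\Hom(C_f,K_f)$ spanned by the maps that factor through $M$.

\begin{lemma}\label{tangent}
Let $f$ be a generic presentation and let $M$ be an $A_\Omega$-module defined over a field $L$. Then
$$\trdeg_kL\geq\dim V_f(M).$$
\end{lemma}

\begin{proof}
Let $\theta=[P_0]-[P_1]$ be the weight of $f$, let $n=\dim\Hom(\theta)$, and let $r$ be the rank of $\Hom(f,M)$. Since $M$ is defined over $L$, the condition that $\Hom(g,M)$ has rank at most $r$ defines a closed $L$-subscheme $Z$ of the affine space $\Hom(\theta)\otimes_kL$. The presentation $f$ is an $\Omega$-point of $Z$.

We compute the tangent space $T$ of $Z_\Omega$ at $f$, suppressing $-\otimes_k\Omega$ from the notation. At a matrix of rank $r$, the tangent space to the scheme of matrices of rank at most $r$ consists of the matrices that send its kernel into its image. So $T$ consists of the presentations $h$ such that $\Hom(h,M)$ sends $\Hom(C_f,M)$ into the image of $\Hom(f,M)$.

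Let $\tr\colon\Hom(P_1,\nu P_1)\longrightarrow\Omega$ be the canonical functional. For every module $X$, the pairing
$$\Hom(P_1,X)\times\Hom(X,\nu P_1)\longrightarrow\Omega,\qquad(a,b)\mapsto\tr(ba),$$
is perfect. For $X=M$, the annihilator of the image of $\Hom(f,M)$ is $\Hom(M,K_f)$, by \eqref{sequence}. Hence $h$ lies in $T$ if and only if $\tr(\beta\alpha h)=0$ for all $\alpha\colon C_f\longrightarrow M$ and $\beta\colon M\longrightarrow K_f$. Now take $X=P_0$, and regard $\Hom(C_f,K_f)$ as a subspace of $\Hom(P_0,\nu P_1)$. We see that $T$ is the annihilator of $V_f(M)$, so that $\dim T=n-\dim V_f(M)$.

Let $L(f)$ be the field generated by $L$ and the coordinates of $f$. The closure of $f$ in $Z$ is an irreducible $L$-variety of dimension $\trdeg_LL(f)$. All components of its base change to $\Omega$ have this dimension, and one of them passes through $f$. Therefore $\trdeg_LL(f)\leq\dim T$. As $f$ is generic, we conclude that
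$$n\leq\trdeg_kL(f)\leq\trdeg_kL+n-\dim V_f(M).\qedhere$$
\end{proof}

\begin{proposition}\label{moves}
Let $f$ be a generic presentation of weight $\theta$ and let $S$ be an $\eta$-stable $A_\Omega$-module, for some weight $\eta$. Assume that $S$ is a submodule of $K_f$ with $\theta(S)\geq0$, or a quotient of $C_f$ with $\theta(S)\leq0$. Then
$$\trdeg_kk(S)\geq|\theta(S)|+1.$$
In particular, $S$ lies in $\mathbf{F}^k_\eta$.
\end{proposition}

\begin{proof}
In the first case, composition with the inclusion $S\longrightarrow K_f$ embeds $\Hom(C_f,S)$ into $V_f(S)$. By \eqref{euler}, we have
$$\hom(C_f,S)=\theta(S)+\hom(S,K_f)\geq\theta(S)+1.$$
Now apply Lemma \ref{tangent} with $L=k(S)$. The second case is dual. The last claim follows from Proposition \ref{criterion}.
\end{proof}

We can now read off the type of a weight from a single generic presentation.

\begin{theorem}\label{thm moving}
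Let $f$ be a generic presentation of weight $\theta$. Then the following holds.
\begin{enumerate}
\item $\theta$ is rigid if and only if $C_f\in\T_\theta$ and $K_f\in\F_\theta$. If $\theta$ is not rigid, then $m(A)\geq1$.
\item $\theta$ is tame if and only if $C_f\in\oT_\theta$ and $K_f\in\oF_\theta$. If $\theta$ is wild, then $m(A)\geq2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{closed}, the conditions on $C_f$ and $K_f$ do not depend on the choice of the generic presentation. We fix a generic pair $(f,g)$ of weight $\theta$.

$(1)$: Suppose that $\Hom(C_f,K_f)=0$, and let $Q\neq0$ be a quotient of $C_f$. Then $\Hom(Q,K_f)=0$, so $\theta(Q)=\hom(C_f,Q)>0$ by \eqref{euler}. Thus $C_f\in\T_\theta$, and dually $K_f\in\F_\theta$. The converse is clear, as $\Hom(\T_\theta,\F_\theta)=0$.

If $\theta$ is not rigid, we may therefore assume, up to duality, that $K_f\notin\F_\theta$. Then the maximal slope of a submodule of $K_f$ is non-negative. So $K_f$ has a stable submodule $S$ with $\theta(S)\geq0$. By Proposition \ref{moves} and \eqref{trdeg}, we get $m(A)\geq1$.

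$(2)$: Suppose that $\Hom(C_g,K_f)=0$. Every quotient $Q$ of $C_g$ satisfies $\Hom(Q,K_f)=0$, and hence $\theta(Q)\geq0$ by \eqref{euler}. Thus $C_g\in\oT_\theta$, and dually $K_f\in\oF_\theta$.

Conversely, assume that $C_g\in\oT_\theta$ and $K_f\in\oF_\theta$, and suppose that there is a non-zero map $C_g\longrightarrow K_f$. Its image $I$ is $\theta$-semistable. Let $S$ be a $\theta$-stable quotient of $I$. As an $A_{L_g}$-module, $C_g$ is a direct sum of copies of a finite dimensional module in $\oT_\theta$. So its quotient $S$ lies in $\mathbf{T}^{L_g}_\theta$, and $S$ is defined over $L_g$ by Proposition \ref{criterion}.

On the other hand, $I$ is contained in the $\oT_\theta$-torsion part of $K_f$. This torsion part is semistable and defined over $L_f$. By Lemma \ref{extension}, its composition factor $S$ is defined over $L_f$ as well. Hence $k(S)\subseteq L_f\cap L_g=k$. But $S$ is a quotient of $C_g$ with $\theta(S)=0$, which contradicts Proposition \ref{moves}. So $\theta$ is tame.

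Finally, if $\theta$ is wild, we may assume, up to duality, that $K_f\notin\oF_\theta$. Then $K_f$ has a stable submodule $S$ with $\theta(S)\geq1$, and Proposition \ref{moves} gives $m(A)\geq2$.
\end{proof}

\begin{example}
Let $A$ be the path algebra of the Kronecker quiver with three arrows. Let $\theta=[P_0]-[P_1]$, where $P_0$ and $P_1$ are indecomposable with $\hom(P_1,P_0)=3$. For a generic presentation $f$ of weight $l\theta$, the module $S=K_f$ is the general representation of dimension vector $(2l,l)$. It is stable, and $(l\theta)(S)=l^2$. Its moduli space has dimension $1-(4l^2+l^2-6l^2)=l^2+1$. So the bound in Proposition \ref{moves} is attained.
\end{example}

To go back from moduli spaces to weights, we intersect determinantal divisors. Part (1) below is known (see \cite{BST,Yu}), and part (2) is a standard kind of argument (compare \cite{Pf}). Part (3) extends the description of stable components from tame algebras (see \cite{CK}) to $E$-tame algebras.

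\begin{proposition}\label{divisors}
Let $Z^s$ be an irreducible component of $\M^s_\theta(d)$ of dimension $r$. Then the following holds.
\begin{enumerate}
\item If $r\geq1$, then $\theta$ is not rigid.
\item If $r\geq2$, then $\theta$ is wild.
\item If $r=1$ and $\theta$ is tame, then $Z^s$ is a rational curve.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z$ be the closure of $Z^s$ in $\M^{ss}_\theta(d)$. By Section \ref{moduli}, finitely many determinantal semi-invariants have no common zero on $Z$. Taking direct sums of presentations, we may assume that they all come from $\Hom(l\theta)$ for the same $l$. Let $(f,g)$ be a generic pair of weight $l\theta$, and let $D_f$ and $D_g$ be the corresponding zero loci in $Z_\Omega$.

The locus $D_f$ contains no point defined over $k$, and $D_g$ contains no point defined over $L_f$. Both are zero loci of sections of an ample line bundle. So, for $r\geq1$, the set $D_f$ is non-empty of dimension $r-1$. It meets the boundary $Z\setminus Z^s$, which is defined over $k$, in a set of smaller dimension. Since $D_f$ is defined over $L_f$, we see in the same way that, for $r\geq2$, the set $D_f\cap D_g$ is non-empty of dimension $r-2$ and meets the boundary in a set of smaller dimension. Hence these sets contain stable points.

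$(1)$: A stable point $S$ of $D_f$ satisfies $\Hom(C_f,S)\neq0$. Therefore $C_f\notin\T_\theta$. By Theorem \ref{thm moving}, the weight $l\theta$ is not rigid, and so neither is $\theta$.

$(2)$: A stable point $S$ of $D_f\cap D_g$ admits non-zero maps $C_g\longrightarrow S$ and $S\longrightarrow K_f$. Suppose that $\theta$, and hence $l\theta$, is tame. Then $C_g\in\oT_\theta$, so the first map is surjective. The composition is then non-zero, contradicting $e(f,g)=0$.

$(3)$: Let $Y$ be the normalization of the curve $Z$. A power of the semi-invariant given by $f$ defines a divisor $m_1y_1+\dots+m_ty_t$ on $Y_\Omega$, with distinct points $y_i$, with $t\geq1$ and with all $m_i\geq1$. Its class in $\Pic(Y_\Omega)$ is defined over $k$. No $y_i$ is defined over $k$, so these points correspond to pairwise non-isomorphic $\theta$-stable modules $S_1,\dots,S_t$.

For each $i$, there are non-zero maps $C_f\longrightarrow S_i\longrightarrow K_f$. As $C_f\in\oT_\theta$ and $K_f\in\oF_\theta$, the first is surjective and the second is injective. The images in $K_f$ are pairwise non-isomorphic simple objects of $\W_\theta$ and their sum is semistable, so this sum is direct. Hence $V_f(S_1\oplus\dots\oplus S_t)$ has dimension at least $t$. By Lemma \ref{tangent}, the tuple $(y_1,\dots,y_t)$ is a generic point of $Y^t$.

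It follows that the morphism $Y^t\longrightarrow\Pic(Y)$ sending $(x_1,\dots,x_t)$ to $\sum m_ix_i$ is constant. So $m_1(x-x')$ is principal for all points $x$ and $x'$ of $Y$. Thus the Jacobian of $Y$ is annihilated by $m_1$, and $Y$ has genus zero.
\end{proof}

\section{Scaling weights}\label{scaling}

In this section, we let $l$ grow in $\Hom(l\theta)=\Hom(\theta)\otimes_kM_l(k)$. We need Amitsur's theorem on generic matrices (see \cite{Fo}). Consider at least two $l\times l$ matrices whose entries are algebraically independent over $k$ and generate a field $L$. These matrices lie in a division subring $\Delta$ of $M_l(L)$, of dimension $l^2$ over its centre $F\subseteq L$, such that $\Delta\otimes_FL=M_l(L)$. The next lemma is modelled on the regularity lemma of \cite{IQS} and on its proof in \cite{DM}.

\begin{lemma}\label{divisible}
Let $f$ be a generic presentation of weight $l\theta$ and let $\eta$ be any weight. Then the dimension vectors of the $\T_\eta$-torsion part and of the $\oT_\eta$-torsion part of $K_f$ are divisible by $l$. The dual statement holds for $C_f$.
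\end{lemma}

\begin{proof}
Write $\theta=[P_0]-[P_1]$, and choose a basis $h_1,\dots,h_n$ of $\Hom(\theta)$. Then $f=\sum h_i\otimes X_i$ for generic $l\times l$ matrices $X_i$. After adding two more generic matrices, we find $\Delta$ and $F$ as above with all $X_i$ in $\Delta$. Let $G$ be the kernel of
$$\sum\nu h_i\otimes X_i\colon\nu P_1\otimes_k\Delta\longrightarrow\nu P_0\otimes_k\Delta,$$
where the $X_i$ act by left multiplication. Then $G$ is a finite dimensional $A_F$-module on which $\Delta$ acts from the right by endomorphisms. Since $\Delta\otimes_F\Omega=M_l(\Omega)$, we have $G\otimes_F\Omega\cong K_f^{\,l}$.

Let $tG$ be either of the two torsion parts of $G$. It is stable under all endomorphisms of $G$. So, at each vertex, it is a vector space over $\Delta$, and its dimension vector over $F$ is divisible by $l^2$. By Lemma \ref{extension}, this vector is $l$ times the dimension vector of $tK_f$.
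\end{proof}

Recall the {\bf canonical decomposition} from \cite[Theorem 4.4]{DF} (see also \cite{AI}). A weight is called indecomposable if its general presentation is indecomposable. Every weight $\theta$ can be written, uniquely up to order, as a sum $\theta_1+\dots+\theta_t$ of indecomposable weights with $e(\theta_i,\theta_j)=0$ for $i\neq j$. A general presentation of weight $\theta$ is then a direct sum of presentations of weights $\theta_i$. By the additivity of $e$, the weight $\theta$ is tame if and only if moreover $e(\theta_i,\theta_i)=0$ for all $i$.

For a wild weight, the canonical decomposition need not be compatible with scaling (see \cite{AI}). Nevertheless, wildness itself is.

\begin{theorem}\label{rays}
Every positive multiple of a wild weight is wild.
\end{theorem}

\begin{proof}
Fix a weight $\theta$. Let $p(l)$ be the maximal value of $\theta$ on the submodules of $K_f$, where $f$ is generic of weight $l\theta$. For any module, this maximum is attained at the $\T_\theta$-torsion part. So it is additive on direct sums, and Lemma \ref{closed}, applied to a direct sum of two generic presentations, gives
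\begin{equation}\label{subadditive}
0\leq p(l+l')\leq p(l)+p(l').
\end{equation}
Moreover, $p(l)$ is divisible by $l$, by Lemma \ref{divisible}. The same holds for the maximal value $q(l)$ of $-\theta$ on the quotients of $C_f$. By Theorem \ref{thm moving}, the weight $l\theta$ is tame if and only if $p(l)=q(l)=0$.

Now assume that some positive multiple of $\theta$ is tame. By \eqref{subadditive}, the functions $p$ and $q$ are bounded. By divisibility, they vanish for all large $l$. So we can choose $l$ such that both $l\theta$ and $(l+1)\theta$ are tame. Write their canonical decompositions as $\sum a_j\eta_j$ and $\sum b_j\eta_j$, with distinct indecomposable weights $\eta_j$ and integers $a_j,b_j\geq0$.

By tameness, both $\sum(l+1)a_j\eta_j$ and $\sum lb_j\eta_j$ are canonical decompositions of $l(l+1)\theta$. Hence $(l+1)a_j=lb_j$, and $l$ divides $a_j$. So $\theta=\sum(a_j/l)\eta_j$, where $e(\eta_i,\eta_j)=0$ for all $\eta_i$ and $\eta_j$ that occur, including $i=j$. Thus $\theta$ is tame.
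\end{proof}

Recall that $A$ is {\bf strictly wild} if there is a fully faithful exact functor from the finite dimensional $k\langle x,y\rangle$-modules to $\fpmod(A)$.

\begin{theorem}\label{thm wild}
Assume that $A$ has a wild weight. Then there are a weight $\eta$ and a constant $c>0$ such that the following holds for every $r\geq1$.
\begin{enumerate}
\item There is a dimension vector $d$ with $|d|\geq r$ and $\dim\M^s_\eta(d)\geq c|d|^2$.
\item There are non-isomorphic $\eta$-stable $A$-modules $S$ and $S'$ with $\ext^1(S,S')\geq r$.
\end{enumerate}
In particular, $A$ is strictly wild.
\end{theorem}

\begin{proof}
Let $\theta$ be wild, and let $p$ and $q$ be as in the previous proof. If $p(l)=0$ and $q(l')=0$, then $ll'\theta$ is tame by \eqref{subadditive}, contradicting Theorem \ref{rays}. The assertions are invariant under duality, so we may assume that $p(l)>0$ for all $l$.

We first stabilize the part of maximal slope. For $f$ generic of weight $l\theta$, let $s(l)>0$ be the maximal slope, with respect to $\theta$, of a submodule of $K_f$. By Lemma \ref{divisible}, the largest submodule of this slope has dimension vector $l\alpha(l)$ for an integral vector $\alpha(l)$. These vectors are bounded, because $\dim K_f$ grows at most linearly in $l$. So the pair $(s(l),|\alpha(l)|)$ takes only finitely many values. Let $(s,a)$ be the smallest of them in the lexicographic order, attained at $l_0$.

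Let $l$ be a multiple of $l_0$. Applying Lemma \ref{closed} to a direct sum of generic presentations of weight $l_0\theta$, we get $(s(l),|\alpha(l)|)\leq(s,a)$. Hence
\begin{equation}\label{stable type}
(s(l),|\alpha(l)|)=(s,a)\quad\text{for all multiples $l$ of $l_0$.}
\end{equation}
Let $\eta$ be a weight which is a positive multiple of $\theta-s[A]$. For a multiple $l$ of $l_0$, take a generic pair $f\colon P_1\longrightarrow P_0$ and $f'\colon P_1'\longrightarrow P_0'$ of weight $l\theta$. Let $N\subseteq K_f$ and $N'\subseteq K_{f'}$ be the largest submodules of slope $s$. They are $\eta$-semistable of dimension $la$. Choose an $\eta$-stable submodule $S$ of $N$.

$(1)$: By Proposition \ref{moves}, and since $\dim S\leq la$, we have
$$\trdeg_kk(S)>l\,\theta(S)=ls\dim S\geq\frac{s}{a}(\dim S)^2.$$
As $\theta(S)\geq1$, this transcendence degree tends to infinity with $l$. By \eqref{trdeg}, so does $\dim S$. This proves $(1)$ with $c=s/a$.

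$(2)$: For a map $h\colon P_1\longrightarrow P_0'$, consider the presentation
$$f_h=\begin{pmatrix}f&0\\h&f'\end{pmatrix}\colon P_1\oplus P_1'\longrightarrow P_0\oplus P_0'$$
of weight $2l\theta$. There is an exact sequence $0\longrightarrow K_{f'}\longrightarrow K_{f_h}\longrightarrow K_f$. By \eqref{stable type} and Lemma \ref{closed}, the module $K_{f_h}$ has a submodule $N_h$ of slope $s$ and dimension $2la$. Its intersection with $K_{f'}$ and its image in $K_f$ have slope at most $s$, if they are non-zero. So they have slope exactly $s$ and are contained in $N'$ and $N$, respectively. Comparing dimensions, we obtain an exact sequence
$$0\longrightarrow N'\longrightarrow N_h\longrightarrow N\longrightarrow0.$$
Let $\xi_h\in\Ext^1(S,N')$ be its pullback to $S$.

Write $\iota\colon S\longrightarrow\nu P_1$ for the inclusion, and let $J$ be the image of $\nu f'$. Since $S$ lies in the image of $K_{f_h}$, the map $\nu h\circ\iota$ takes values in $J$. The preimage of $S$ in $K_{f_h}$ is the pullback of
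$$0\longrightarrow K_{f'}\longrightarrow\nu P_1'\longrightarrow J\longrightarrow0$$
along $-\nu h\circ\iota$. It is also the pushout of $\xi_h$ along $N'\longrightarrow K_{f'}$.

Now $\nu P_0'$ is injective, and $\nu$ is fully faithful on projective modules. So every map $S\longrightarrow\nu P_0'$ has the form $\nu h\circ\iota$ for some $h$. In particular, $\Hom(S,J)=\Hom(S,\nu P_0')$. As $\nu P_1'$ is injective too, it follows that
$$\Ext^1(S,K_{f'})\cong\operatorname{coker}\big(\Hom(S,\nu P_1')\longrightarrow\Hom(S,\nu P_0')\big)\cong\mathfrak{D}\Hom(C_{f'},S),$$
and that every element of this space is the image of some $\xi_h$. By \eqref{euler}, we conclude that
$$\ext^1(S,N')\geq\hom(C_{f'},S)\geq l\,\theta(S).$$
The module $N'$ has at most $la$ composition factors in $\W_\eta$. So one of them, say $S'$, satisfies
$$\ext^1(S,S')\geq\frac{\theta(S)}{a}=\frac{s}{a}\dim S,$$
which is at least $r$ for large $l$. By Lemma \ref{extension}, the modules $S$ and $S'$ are defined over $L_f$ and $L_{f'}$, respectively. Since $L_f\cap L_{f'}=k$ and $k(S)\neq k$, they are not isomorphic.

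It remains to descend to $k$. For a pair of modules, the conditions that both are $\eta$-stable, that $\Hom(S,S')=0$ and that $\ext^1(S,S')\geq r$ define a constructible subset of a product of two module varieties over $k$. This subset has an $\Omega$-point, and hence a $k$-point.

Finally, take $r=3$. Then $S$ and $S'$ are orthogonal bricks with $\ext^1(S,S')\geq3$. The extensions between their direct sums give a fully faithful exact functor from the representations of the Kronecker quiver with three arrows to $\fpmod(A)$ (see \cite{Ri}). As this quiver is strictly wild, so is $A$.
\end{proof}

Putting everything together, we obtain the result stated in the introduction.

\begin{corollary}\label{trichotomy}
Exactly one of the following holds.
\begin{enumerate}
\item $A$ is $E$-finite, and $m(A)=0$.
\item $A$ is $E$-tame but not $E$-finite, and $m(A)=1$. Every irreducible component of a moduli space of stable modules is a point or a rational curve.
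\item $A$ is not $E$-tame, and $m(A)=\infty$. The algebra $A$ is strictly wild, and there are $\eta$ and $c>0$ such that $\dim\M^s_\eta(d)\geq c|d|^2$ for infinitely many $d$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $A$ is $E$-finite, then $m(A)=0$ by Proposition \ref{divisors}(1). If $A$ is $E$-tame but not $E$-finite, then $m(A)\geq1$ by Theorem \ref{thm moving}(1), and the remaining claims follow from parts (2) and (3) of Proposition \ref{divisors}. The last case is Theorem \ref{thm wild}.
\end{proof}

In particular, an algebra that is not strictly wild is $E$-tame. The same holds for an algebra whose bricks depend on a bounded number of parameters. Both statements extend the $E$-tameness of tame algebras from \cite{PY}.

\section{Case study: algebras with two simple modules}\label{two}

A two-term complex $f$ with $e(f,f)=0$ is called {\bf presilting}. The classes of its indecomposable summands span a cone in $K_0(\proj(A))\otimes\mathbb{R}$. These cones form the {\bf $g$-vector fan} of $A$, and the integral points in its support are the rigid weights. The fan is finite if and only if $A$ has only finitely many bricks. In this case, $A$ is called {\bf $\tau$-tilting finite}, and the fan is complete, so that $A$ is $E$-finite. We refer to \cite{AIR,DIJ} for these facts.

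For an $E$-finite algebra, the fan is finite along every rational plane. This follows from a version of the Euclidean algorithm.

\begin{lemma}\label{euclid}
Let $A$ be $E$-finite. Then the cone spanned by any two weights $\theta$ and $\eta$ is covered by finitely many cones of the $g$-vector fan.
\end{lemma}

\begin{proof}
We use induction on $e(\theta,\eta)+e(\eta,\theta)$. By semicontinuity, there are presilting presentations $f$ and $g$ of weights $\theta$ and $\eta$ with $e(f,g)=e(\theta,\eta)$ and $e(g,f)=e(\eta,\theta)$. If both numbers vanish, then $f\oplus g$ is presilting and its cone contains $\theta$ and $\eta$.

Otherwise, we may assume that there is a non-zero map $\xi\colon f\longrightarrow g[1]$. Complete it to a triangle
$$g\longrightarrow z\longrightarrow f\overset{\xi}{\longrightarrow}g[1],$$
where $z$ is a two-term complex of class $\theta+\eta$. Applying $\Hom(f,-)$, we see that $\Hom(f,z[1])$ is a quotient of $\Hom(f,g[1])$ in which $\xi$ vanishes. Applying $\Hom(-,g)$, we see the same for $\Hom(z,g[1])$. So $e(f,z)$ and $e(z,g)$ are both smaller than $e(f,g)$. Since $f$ and $g$ are presilting, the triangle also shows that $e(z,f)$ and $e(g,z)$ are at most $e(g,f)$.

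Thus the induction hypothesis applies to the pairs $(\theta,\theta+\eta)$ and $(\theta+\eta,\eta)$. Their cones cover the given one.
\end{proof}

\begin{proposition}\label{rank two}
Assume that $A$ has two simple modules up to isomorphism. Then the following conditions are equivalent.
\begin{enumerate}
\item $A$ is $\tau$-tilting finite;
\item $A$ has only finitely many bricks of each dimension;
\item $m(A)=0$;
\item $A$ is $E$-finite.
\end{enumerate}
\end{proposition}

\begin{proof}
$(1)\Rightarrow(2)\Rightarrow(3)$: This is clear, since stable modules are bricks.

$(3)\Rightarrow(4)$: This follows from Theorem \ref{thm moving}(1).

$(4)\Rightarrow(1)$: By Lemma \ref{euclid}, each of the four quadrants of the plane $K_0(\proj(A))\otimes\mathbb{R}$ is covered by finitely many cones of the $g$-vector fan. Distinct cones of a fan have disjoint relative interiors, so the fan is finite.
\end{proof}

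\section{Connections with brick Brauer--Thrall conjectures}\label{bricks}

Consider the following statements about an algebra $A$ with infinitely many bricks.
\begin{enumerate}
\item[(D)] Some weight is not rigid (Demonet \cite{De}).
\item[(S)] For some $\theta$, there are infinitely many $\theta$-stable modules of the same dimension (Pfeifer \cite{Pf}).
\item[(B)] There are infinitely many bricks of the same dimension (Mousavand \cite{Mo}; Schroll, Treffinger and Valdivieso \cite{STV}).
\item[(E)] There is an infinite set of pairwise orthogonal bricks (Enomoto \cite{En}).
\end{enumerate}
Each of them is conjectured to hold for all such algebras. Statement (S) was known to imply the other three. We can now add the implication from (D) to (S), without the hypothesis of $E$-tameness needed in \cite{Pf}.

\begin{corollary}\label{conjectures}
Let $A$ be an algebra with infinitely many bricks. Then \textup{(D)} and \textup{(S)} are equivalent, and they imply \textup{(B)} and \textup{(E)}. All four statements hold if the $g$-vector fan of $A$ is not dense, or if $A$ has two simple modules.
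\end{corollary}

\begin{proof}
Statement (D) says that $A$ is not $E$-finite, and (S) says that $m(A)\geq1$. These are equivalent by Corollary \ref{trichotomy}. Non-isomorphic $\theta$-stable modules are orthogonal bricks, so (S) implies (B) and (E).

If the fan is not dense, then its complement contains a non-empty open cone, and hence an integral point. So (D) holds. For two simple modules, we use Proposition \ref{rank two}.
\end{proof}

\begin{remark}
A counterexample to any of the four statements must therefore have at least three simple modules, and its $g$-vector fan must be infinite and contain every rational point. By Corollary \ref{test}, such an algebra would have the property that, for every weight $\theta$, all $\theta$-stable $A_\Omega$-modules lie in the lifted torsion class $\mathbf{T}^k_\theta$. Our arguments start from a weight that is not rigid, so they do not decide whether such an algebra exists.
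\end{remark}

\end{document}
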